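\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal #1}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\setlist[enumerate]{label=$\mathrm{(\roman*)}$}

\begin{document}

\title[The fundamental principle for periodic operators]{The fundamental principle for periodic Schr\"odinger operators}
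\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Ehrenpreis--Palamodov fundamental principle for Schr\"odinger operators with smooth periodic electric and magnetic potentials in every dimension $d\geq 2$: each solution on a convex open set is an absolutely convergent series of Bloch solutions with complex quasimomenta. The potentials may be complex, and the solution is not subject to any growth condition. Earlier Floquet expansions apply to solutions on the whole space that have prescribed growth. We also obtain a support theorem of Paley--Wiener type and a Runge theorem for Bloch solutions. In the plane, the expansion of entire solutions extends to all smooth periodic elliptic operators of second order with real principal part.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every solution of a linear ordinary differential equation with constant coefficients is a finite sum of exponential polynomials. This theorem of Euler has two classical generalizations. Floquet's theorem allows periodic coefficients. The \emph{fundamental principle} of Ehrenpreis and Palamodov allows several variables, and represents every solution on a convex open set as a superposition of exponential polynomial solutions.

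A common generalization should represent the solutions of a periodic partial differential equation by those solutions on which the period lattice acts through a finite-dimensional, in general non-unitary, representation. For elliptic equations, Kuchment and Palamodov found such representations under two restrictions that are absent from the fundamental principle: the solution has to exist on the whole space, and it has to obey a growth bound. We review their work in Section~\ref{sec:context}.

In this article we remove both restrictions for the Laplacian with arbitrary smooth periodic lower order terms. It turns out that, from dimension two on, one-dimensional representations suffice and the superposition can be taken to be a series.

\subsection{Main results}

Let $d\geq 2$, let $\Gamma$ be a lattice in $\R^d$, and set $\T\coloneqq\R^d/\Gamma$ and $D\coloneqq-\iu\nabla$. We consider the operator
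\begin{equation}\label{eq:L}
 L \coloneqq -\Delta + 2A\cdot D + V\,,\qquad A\in C^\infty(\T;\C^d)\,,\quad V\in C^\infty(\T;\C)\,.
\end{equation}
This covers $(D+A)^2+V-\lambda$ for every energy $\lambda\in\C$. After division by $\sigma$ it also covers $-\nabla\cdot\sigma\nabla-\lambda$ for a smooth, positive, periodic function $\sigma$. For an open set $\Omega\subseteq\R^d$ we put
\[
 \Sol(\Omega)\coloneqq\{u\in C^\infty(\Omega) : Lu=0\}\,.
\]
A \emph{Bloch solution} with \emph{quasimomentum} $k\in\C^d$ is an element of $\Sol(\R^d)$ of the form
\[
 \psi_{k,p}(x)\coloneqq e^{\iu k\cdot x}p(x)\,,\qquad p\in C^\infty(\T)\,.
\]

\begin{thm}[Fundamental principle; coarse statement]\label{thm:coarse}
Let $\Omega\subseteq\R^d$ be open and convex, and let $u\in\Sol(\Omega)$. Then there are Bloch solutions $u_1,u_2,\ldots$ such that
\[
 u=\sum_{j=1}^\infty u_j\quad\text{on $\Omega$}\,,\qquad\text{and}\qquad \sum_{j=1}^\infty\,\max_{K}|\partial^\alpha u_j|<\infty
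\]
for every compact set $K\subset\Omega$ and every multi-index $\alpha$.
\end{thm}

The refined statement, Theorem~\ref{thm:refined}, shows that a single sequence of Bloch solutions serves for all $\Omega$ and all $u$, and it specifies the space of coefficients.

We deduce the expansion from a dual statement. For $R\geq0$ let $\mc B_R$ be the set of pairs $(k,p)$ such that $\psi_{k,p}$ is a Bloch solution, $\|p\|_{L^2(\T)}=1$ and $|\Ima k|\geq R$. For a nonempty compact set $K\subset\R^d$ we define the weight
\[
 \omega_K(k)\coloneqq\max_{x\in K}\bigl|e^{\iu k\cdot x}\bigr|\,.
\]
We write $L^t$ for the formal transpose of $L$.

\begin{thm}[Support theorem]\label{thm:support}
Let $K\subset\R^d$ be nonempty, compact and convex, let $R\geq0$, and let $\varphi\in L^2(\R^d)$ have compact support. The following are equivalent:
\begin{enumerate}
\item For each $\eps>0$ there is $C_\eps>0$ such that
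\[
 \Bigl|\int_{\R^d}\varphi\,\psi_{k,p}\,dx\Bigr|\leq C_\eps\, e^{\eps|\Ima k|}\,\omega_K(k)\qquad\text{for all $(k,p)\in\mc B_R$}\,.
\]
\item There is $w\in H^2_{\mathrm{loc}}(\R^d\setminus K)$ that vanishes outside a bounded set and satisfies $L^tw=\varphi$ on $\R^d\setminus K$.
\end{enumerate}
\end{thm}

For approximation, as opposed to expansion, convexity is not needed.

\begin{thm}[Runge property]\label{thm:runge}
Let $R\geq 0$, and let $\Omega\subseteq\R^d$ be an open set whose complement has no compact connected component. Then the span of $\{\psi_{k,p}:(k,p)\in\mc B_R\}$ is dense in $\Sol(\Omega)$ for the topology of $C^\infty(\Omega)$.
\end{thm}

In dimension two the principal part may vary as well.

\begin{thm}[Planar operators]\label{thm:planar}
Let $\mc L$ be an elliptic operator of second order on $\R^2$ with smooth $\Gamma$-periodic coefficients and real principal part. Then the conclusion of Theorem~\ref{thm:coarse} holds for $\mc L$ and $\Omega=\R^2$.
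\end{thm}

\subsection{Motivation and mathematical context}\label{sec:context}

\subsubsection{Brief review of the constant coefficient case}
For an operator with constant coefficients, Malgrange~\cite{Malgrange} proved that the exponential polynomial solutions are dense among all solutions on a convex open set. Ehrenpreis~\cite{Ehrenpreis} and Palamodov~\cite{PalamodovBook} strengthened density to an integral representation over the complex characteristic variety. The representing measures integrate each of the weights $\omega_K$, $K\subset\Omega$. The proofs rest on division and extension theorems with bounds, and the bounds are available because the variety is algebraic.

If $A$ and $V$ are constant, Theorem~\ref{thm:refined} is a representation of this kind with a discrete measure. Series expansions of this type are also a classical topic in complex analysis, in the work of Leont'ev and Korobeinik; see~\cite{Korobeinik}.

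\subsubsection{Previous results for periodic operators, and their relation to Theorem~\ref{thm:coarse}}
Following the note~\cite{ZelenkoKuchment}, Kuchment~\cite{Kuchment82, KuchmentBook} represented solutions of prescribed growth, in particular those of growth $O(e^{a|x|})$ on $\R^d$, as integrals of \emph{Floquet solutions}. These are solutions $e^{\iu k\cdot x}\sum_\alpha x^\alpha p_\alpha(x)$ with finitely many periodic functions $p_\alpha$. Palamodov~\cite{Palamodov93} obtained a representation of the solutions of growth $O(e^{a|x|})$ by means of a holomorphic family of finite-dimensional spaces of Floquet solutions. For real operators of second order, Kuchment and Pinchover~\cite{KP} represented certain classes of exponentially bounded solutions by positive Bloch solutions. For equations in divergence form, Armstrong, Kuusi and Smart~\cite{AKS} proved quantitative approximation by solutions of polynomial growth on large scales. A survey of the field is~\cite{KuchmentSurvey}.

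The theorems of Kuchment and Palamodov hold for elliptic systems of any order, a class much larger than~\eqref{eq:L}. However, a bound $O(e^{a|x|})$ confines the quasimomenta that occur to a region in which $\Ima k$ is bounded. This region is compact modulo the dual lattice, so that qualitative analytic geometry is sufficient. A solution of arbitrary growth, or a solution that does not continue beyond $\Omega$, involves unbounded $\Ima k$. One then needs estimates at infinity on the \emph{Fermi variety}, the set of all quasimomenta of Bloch solutions. This variety is transcendental, and the number of its sheets that meet a unit ball is in general unbounded. To our knowledge, no Floquet expansion of arbitrary solutions on $\R^d$, or on bounded convex domains, was known for $d\geq2$, even for $-\Delta+V$. We make no claim about variable principal parts in dimension $d\geq3$.

\subsubsection{Sources of the methods}
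The use of quasimomenta with large imaginary part is due to Thomas~\cite{Thomas}. The removal of a first order term by a conjugation of order zero goes back to Nakamura and Uhlmann~\cite{NU} and, for periodic operators, to Sobolev~\cite{Sobolev}; Lemma~\ref{lem:gauge} is an elementary version of this device. The splitting of Fourier modes into resonant and nonresonant ones is standard; see~\cite{FKT, Karpeshina}. Liu~\cite{Liu} recently used imaginary rays of irrational direction to separate modes in his proof that the Bloch variety is irreducible. The functions $w_\tau$ in Section~\ref{sec:halfspace} are modelled on Faddeev's Green functions~\cite{Faddeev}. Theorem~\ref{thm:support} is a periodic analogue of P\'olya's indicator theorem and of the convex scattering support of Kusiak and Sylvester~\cite{KS}. The duality arguments in Section~\ref{sec:end} follow the pattern of~\cite{Lax, Malgrange, Korobeinik}. None of the results of these works is assumed in our proofs.

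\subsection{Survey of proofs and organization of this article}

Section~\ref{sec:objects} fixes notation and contains the refined statement. In Section~\ref{sec:reductions} we derive Theorems~\ref{thm:coarse} and~\ref{thm:planar} from it. The main task is then the implication (i)$\Rightarrow$(ii) of Theorem~\ref{thm:support}.

The Floquet transform turns $L^t$ into a family of operators $P(k)$ on the torus and $\varphi$ into an entire function $f(k)$. Condition~(i) says that $f(k)$ is close to the range of $P(k)$ for each single $k$. This is explained in Section~\ref{sec:periodization}.

We do not attempt to control the whole Fermi variety. We only study $P(k)$ when $\Ima k$ is close to $\tau\theta$, where $\tau$ is large and $\theta$ is a \emph{Diophantine direction}. Many Fourier modes may be resonant there, but any two of them are far apart and therefore hardly interact. In Section~\ref{sec:normal} we reduce $P(k)$ to a finite matrix that is diagonal up to an arbitrarily high power of $1/\tau$.

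The zero sets of the diagonal entries are pairwise transversal. In Section~\ref{sec:division} we use this and the maximum principle to pass from pointwise to \emph{holomorphic} approximate solutions of $P(k)w=f(k)$ on small balls. Only a power of $\tau$ is lost.

In Section~\ref{sec:halfspace} we patch the local solutions together, invert the Floquet transform at height $\tau\theta$ and let $\tau\to\infty$. The limit solves $L^tw=\varphi$ on a half-space with normal $\theta$, and it vanishes beyond the support of $\varphi$. By unique continuation, the solutions for different $\theta$ agree. Thus the different directions are glued in physical space, and we never have to cross the non-Diophantine directions. This step and the passage to series are carried out in Section~\ref{sec:end}.

\section{Essential objects and the refined statement of Theorem~\ref{thm:coarse}}\label{sec:objects}

\subsection{General notation}
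The dot denotes the bilinear product on $\C^d$, and $|\cdot|$ the Hermitian norm. We write $B(k,r)$ for open balls in $\C^d$. The support function of a compact set $K$ is $h_K(\eta)\coloneqq\max_{x\in K}\eta\cdot x$, so that
\[
 \omega_K(k)=e^{h_K(-\Ima k)}\,.
\]
The torus $\T$ carries its Haar probability measure. The dual lattice is
\[
 \Gamma^*\coloneqq\{m\in\R^d: m\cdot\gamma\in2\pi\Z\text{ for all }\gamma\in\Gamma\}\,,
\]
and $e_m(x)\coloneqq e^{\iu m\cdot x}$ for $m\in\Gamma^*$. A norm without index is the norm of $L^2(\T)$ or an operator norm. For compact $K\subset\R^d$ and $v\in L^2(\T)$ we have
\begin{equation}\label{eq:local}
 \bigl\|e^{\iu k\cdot x}v\bigr\|_{L^2(K)}\leq C_K\,\omega_K(k)\,\|v\|\,.
\end{equation}

\subsection{Setting}\label{sec:setting}
The transpose of $L$ is again of the form~\eqref{eq:L}, namely
\[
 L^t=-\Delta+2A'\cdot D+V'\,,\qquad A'\coloneqq-A\,,\quad V'\coloneqq V-2(D\cdot A)\,.
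\]
We use two classical facts about $L$ and $L^t$.

\emph{Interior regularity.} A distribution $w$ with $Lw\in L^2_{\mathrm{loc}}$ lies in $H^2_{\mathrm{loc}}$, and it is smooth if $Lw=0$. If $K'\subset\Omega$ is a compact neighborhood of a compact set $K$, then $\max_K|\partial^\alpha u|\leq C\|u\|_{L^2(K')}$ for all $u\in\Sol(\Omega)$. Hence the seminorms $\|\cdot\|_{L^2(K)}$ define the $C^\infty$-topology on $\Sol(\Omega)$. By the Hahn--Banach theorem, each continuous functional on $\Sol(\Omega)$ has the form $u\mapsto\int\varphi u\,dx$, where $\varphi\in L^2$ has compact support in $\Omega$.

\emph{Unique continuation}~\cite{Aronszajn}. A solution of $Lw=0$ on a connected open set vanishes identically if it vanishes on a nonempty open subset.

\subsection{Diophantine directions}
We call a unit vector $\theta\in\R^d$ \emph{Diophantine} if there is $c_\theta>0$ such that
\begin{equation}\label{eq:dioph}
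 |\theta\cdot\mu|\geq c_\theta|\mu|^{-d}\qquad\text{for all $\mu\in\Gamma^*\setminus\{0\}$}\,.
\end{equation}
The unit vectors with $|\theta\cdot\mu|<c|\mu|^{-d}$ form a set of measure $O(c|\mu|^{-d-1})$, which is summable in $\mu$. Therefore the Diophantine vectors have full measure in the sphere. In particular, they are dense.

\subsection{Refined statement of Theorem~\ref{thm:coarse}}
We regard $\mc B_R$ as a subset of the separable metric space $\C^d\times L^2(\T)$. It is nonempty by Theorem~\ref{thm:runge}, since $L$ has nonzero solutions on small balls.

\begin{thm}[Fundamental principle; refined statement]\label{thm:refined}
Let $R\geq0$ and let $(k_j,p_j)_{j\in\N}$ be a dense sequence in $\mc B_R$. Let $\Omega\subseteq\R^d$ be nonempty, open and convex. Then $\Sol(\Omega)$ consists exactly of the functions
\[
 u(x)=\sum_{j=1}^\infty c_j\,e^{\iu k_j\cdot x}p_j(x)
\]
whose coefficients $c=(c_j)$ satisfy
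\begin{equation}\label{eq:coeff}
 \|c\|_K\coloneqq\sum_{j=1}^\infty|c_j|\,\omega_K(k_j)<\infty\qquad\text{for all compact $K\subset\Omega$}\,.
\end{equation}
\end{thm}

\begin{remark}
The weight $\omega_K$ depends only on the convex hull of $K$. A series that satisfies~\eqref{eq:coeff} on some open set therefore converges on its convex hull, which explains the convexity assumption. The assumption $d\geq2$ is necessary: the solution $u(x)=x$ of $u''=0$ is not a limit of sums of Bloch solutions.
\end{remark}

\section{First reductions}\label{sec:reductions}

\begin{proof}[Proof of Theorems~\ref{thm:coarse} and~\ref{thm:planar} assuming Theorem~\ref{thm:refined}]
Put $u_j\coloneqq c_j\psi_{k_j,p_j}$. By~\eqref{eq:local} and~\eqref{eq:coeff}, $\sum_j\|u_j\|_{L^2(K)}$ is finite for all compact $K\subset\Omega$. Interior regularity gives Theorem~\ref{thm:coarse}.

In Theorem~\ref{thm:planar}, the principal part of $\pm\mc L$ defines a smooth Riemannian metric on $\T$. By uniformization, every such metric on a two-dimensional torus is conformally diffeomorphic to a flat torus $\R^2/\Gamma'$. The diffeomorphism lifts to a diffeomorphism $\Phi$ of $\R^2$ with $\Phi(x+\gamma)=\Phi(x)+\Phi_0\gamma$ for $\gamma\in\Gamma$, where $\Phi_0$ is linear and $\Phi_0\Gamma=\Gamma'$. In the coordinates $\Phi$, the operator $\mc L$ is a nowhere vanishing function times a $\Gamma'$-periodic operator of the form~\eqref{eq:L}. A Bloch solution of the latter pulls back to
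\[
 e^{\iu k\cdot\Phi_0x}\Bigl(e^{\iu k\cdot(\Phi(x)-\Phi_0x)}\,p(\Phi(x))\Bigr)\,,
\]
and the bracket is $\Gamma$-periodic. So Theorem~\ref{thm:planar} follows from Theorem~\ref{thm:coarse}.
\end{proof}

Next let $A_0\in\C^d$ be the mean value of $A$. The operator $\tilde L\coloneqq e^{\iu A_0\cdot x}Le^{-\iu A_0\cdot x}$ has the form~\eqref{eq:L} with $A-A_0$ in place of $A$. Its Bloch solutions are the functions $\psi_{k+A_0,p}$, where $\psi_{k,p}$ runs through those of $L$. If $\varphi$ satisfies Theorem~\ref{thm:support}(i) for $L$ and $R$, then $e^{-\iu A_0\cdot x}\varphi$ satisfies it for $\tilde L$ and $R+|A_0|$. Moreover, $\tilde L^t\tilde w=e^{-\iu A_0\cdot x}\varphi$ is equivalent to $L^t(e^{\iu A_0\cdot x}\tilde w)=\varphi$. It is therefore enough to prove the implication (i)$\Rightarrow$(ii) for $\tilde L$.

\begin{center}
\framebox{\begin{minipage}{.8\textwidth}
In Sections~\ref{sec:periodization}--\ref{sec:halfspace} we assume that $A$ has mean value zero, and we fix a Diophantine unit vector $\theta$.
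\end{minipage}}
\end{center}

\section{Periodization}\label{sec:periodization}

For $k\in\C^d$ we define operators $H^2(\T)\to L^2(\T)$ by
\[
 P_0(k)\coloneqq(D+k)^2\,,\qquad P(k)\coloneqq e^{-\iu k\cdot x}L^te^{\iu k\cdot x}=P_0(k)+2A'\cdot(D+k)+V'\,.
\]
For $\varphi\in L^2(\R^d)$ with compact support, the \emph{Floquet transform}
\[
 f(k)(x)\coloneqq\sum_{\gamma\in\Gamma}\varphi(x+\gamma)\,e^{-\iu k\cdot(x+\gamma)}
\]
is an entire function with values in $L^2(\T)$. It satisfies
\begin{equation}\label{eq:fbound}
 \|f(k)\|\leq Ce^{h_{\supp\varphi}(\Ima k)}
\end{equation}
and, for $m\in\Gamma^*$,
\begin{equation}\label{eq:equiv}
 f(k+m)=e_{-m}f(k)\,,\qquad P(k+m)=e_{-m}P(k)e_m\,.
\end{equation}
Let $d\xi$ be the Haar probability measure on $\R^d/\Gamma^*$. Since $e^{\iu k\cdot x}f(k)(x)=\sum_\gamma\varphi(x+\gamma)e^{-\iu k\cdot\gamma}$, we have for each $\eta\in\R^d$ the inversion formula
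\begin{equation}\label{eq:inversion}
 \varphi=\int_{\R^d/\Gamma^*}e^{\iu(\xi+\iu\eta)\cdot x}f(\xi+\iu\eta)\,d\xi\,.
\end{equation}

\begin{lemma}\label{lem:dist}
For each $k\in\C^d$,
\[
 \dist\bigl(f(k),\ran P(k)\bigr)=\frac1{\vol(\R^d/\Gamma)}\,\sup\Bigl\{\Bigl|\int\varphi\,\psi_{-k,p}\,dx\Bigr| : (-k,p)\in\mc B_0\Bigr\}\,,
\]
where the supremum of the empty set is $0$.
\end{lemma}

\begin{proof}
The distance is the supremum of $|\int_\T pf(k)|$ over the unit vectors $p\in L^2(\T)$ that annihilate $\ran P(k)$. The transpose of $P(k)$ is $e^{\iu k\cdot x}Le^{-\iu k\cdot x}$. So these $p$ are smooth and are characterized by $(-k,p)\in\mc B_0$. Unfolding the integral over $\T$ gives the claim.
\end{proof}

\section{A normal form along Diophantine rays}\label{sec:normal}

In this section and the next one we work near a point
\[
 k_0=\xi+\iu\tau\theta\,,\qquad \xi\in\R^d\,,\quad\tau\text{ large}\,.
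\]
All constants, and all lower bounds required of $\tau$, are independent of $\xi$. Constants are also independent of $\tau$.

\subsection{Resonant modes}
We have $P_0(k)e_m=q_m(k)e_m$ with $q_m(k)\coloneqq(m+k)\cdot(m+k)$, and
\begin{equation}\label{eq:q}
 q_m(k_0)=|m+\xi|^2-\tau^2+2\iu\tau\,\theta\cdot(m+\xi)\,.
\end{equation}
We define the set of \emph{resonant modes} and a neighborhood of $k_0$ by
\[
 \mc R\coloneqq\{m\in\Gamma^*:|q_m(k_0)|\leq\tau^{1/2}\}\,,\qquad U\coloneqq B\bigl(k_0,\tfrac1{10}\tau^{-1/2}\bigr)\,.
\]
Let $\Pi$ be the orthogonal projection onto the span of $\{e_m:m\in\mc R\}$, and let $Q\coloneqq1-\Pi$.

\begin{lemma}\label{lem:res}
Let $\tau\geq1$.
\begin{enumerate}
\item If $m\in\mc R$, then $|\theta\cdot(m+\xi)|\leq\frac12\tau^{-1/2}$ and $\bigl||m+\xi|-\tau\bigr|\leq\tau^{-1/2}$. In particular, $\#\mc R\leq C\tau^d$.
\item If $m,m'\in\mc R$ are distinct, then $|m-m'|\geq c_\theta^{1/d}\tau^{1/(2d)}$.
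\item If $m\notin\mc R$ and $k\in U$, then $|q_m(k)|\geq\frac12|q_m(k_0)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(i) is read off from~\eqref{eq:q}. It gives $|\theta\cdot(m-m')|\leq\tau^{-1/2}$, and~\eqref{eq:dioph} yields~(ii). For~(iii) let $q\coloneqq|q_m(k_0)|>\tau^{1/2}$. Then $|m+k_0|^2\leq q+2\tau^2$, and hence
\[
 |q_m(k)-q_m(k_0)|\leq\tfrac15\tau^{-1/2}\bigl(q^{1/2}+\sqrt2\,\tau\bigr)+\tfrac1{100}\leq\Bigl(\tfrac{1+\sqrt2}5+\tfrac1{100}\Bigr)q\leq\tfrac12q\,.\qedhere
\]
\end{proof}

\subsection{Removal of the first order term}
For $s\geq0$, a function $\sigma$ on $\T$ and an operator $B$ we set
\[
 \|\sigma\|_s\coloneqq\sum_{\mu\in\Gamma^*}(1+|\mu|)^s|\hat\sigma(\mu)|\,,\qquad |B|_s\coloneqq\sup_{m\in\Gamma^*}\|e_{-m}Be_m\|_s\,.
\]
Expanding $\sigma$ into its Fourier series shows that
\begin{equation}\label{eq:mult}
 \|e_{-m}B(\sigma e_m)\|_s\leq|B|_s\,\|\sigma\|_s\,.
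\end{equation}
Both norms are Banach algebra norms. The matrix entries of $B$ satisfy $|B_{m+\mu,m}|\leq|B|_s(1+|\mu|)^{-s}$. By Young's inequality, the norm of $B$ on $L^2(\T)$ is at most $C|B|_{d+1}$, and its norm on $H^2(\T)$ is at most $C|B|_{d+3}$.

\begin{lemma}\label{lem:gauge}
Let $s\geq d+3$. For all sufficiently large $\tau$ there is a holomorphic family of invertible operators $S(k)$, $k\in B(k_0,1)$, with $|S^{\pm1}|_s\leq C_s$, such that $B\coloneqq S^{-1}PS-P_0$ satisfies
\begin{equation}\label{eq:B}
 \|e_{-m}Be_m\|_s\leq
 \begin{cases}
  C_s&\text{if $|m+\xi|\leq3\tau$}\,,\\
  C_s|m+\xi|&\text{otherwise}\,.
 \end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $I\coloneqq\{\mu\in\Gamma^*:0<|\mu|\leq\tau^{1/(2d+2)}\}$ and $A'_\tau\coloneqq\sum_{\mu\in I}\widehat{A'}(\mu)e_\mu$. As $A'$ is smooth and has mean value zero,
\begin{equation}\label{eq:tail}
 \|A'-A'_\tau\|_s\leq C_s/\tau\,.
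\end{equation}
For $\eta\in\R^d$ with $|\eta|\leq4\tau$ we put $z\coloneqq\eta+k-\xi$. Then $|z|\leq6\tau$. For $\mu\in I$ and large $\tau$, \eqref{eq:dioph} gives
\[
 |\mu\cdot z|\geq|\mu\cdot\Ima k|\geq c_\theta\tau|\mu|^{-d}-|\mu|\geq\tfrac12c_\theta\tau|\mu|^{-d}\,.
\]
Hence the trigonometric polynomial
\[
 \phi_\eta\coloneqq-\sum_{\mu\in I}\frac{\widehat{A'}(\mu)\cdot z}{\mu\cdot z}\,e_\mu
\]
is holomorphic in $k$, and it solves $z\cdot D\phi_\eta=-z\cdot A'_\tau$. Its $\mu$-th coefficient is $O(|\mu|^d|\widehat{A'}(\mu)|)$, and the $\eta$-gradient of this coefficient is $O(\tau^{-1}|\mu|^{2d+1}|\widehat{A'}(\mu)|)$. Thus
\[
 \|\phi_\eta\|_{s+1}\leq C_s\,,\qquad\|\nabla_\eta\phi_\eta\|_{s+1}\leq C_s/\tau\,.
\]
Fix $\chi\in C_c^\infty(\{|\eta|<4\})$ with $\chi=1$ on $\{|\eta|\leq3\}$. Let $\chi_m\coloneqq\chi((m+\xi)/\tau)$ and $\sigma_m\coloneqq\exp(\chi_m\phi_{m+\xi})$, to be read as $1$ if $\chi_m=0$. The last estimates give
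\[
 \|\sigma_m^{\pm1}\|_{s+1}\leq C_s\,,\qquad\|\sigma_{m+\mu}^{\pm1}-\sigma_m^{\pm1}\|_s\leq C_s|\mu|/\tau
\]
for all $m,\mu\in\Gamma^*$. We define $Se_m\coloneqq\sigma_me_m$ and $S'e_m\coloneqq\sigma_m^{-1}e_m$. Then
\[
 e_{-m}(SS'-1)e_m=\sum_\mu\widehat{\sigma_m^{-1}}(\mu)\,e_\mu\,(\sigma_{m+\mu}-\sigma_m)\,,
\]
so that $|SS'-1|_s\leq C_s/\tau$. In the same way $|S'S-1|_s\leq C_s/\tau$. A Neumann series shows that $S$ is invertible for large $\tau$, with $|S^{-1}|_s\leq C_s$.

With $z=m+k$, the Leibniz rule and the equation for $\phi_{m+\xi}$ yield
\[
 e_{-m}(PS-SP_0)e_m=2\sigma_m\,z\cdot(A'-\chi_mA'_\tau)+(D^2+2A'\cdot D+V')\sigma_m\,.
\]
The last term is bounded in $\|\cdot\|_s$, because the bounds on $\sigma_m$ hold for every $s$. The first term is bounded by~\eqref{eq:tail} if $|m+\xi|\leq3\tau$, and it is $O(|m+\xi|)$ otherwise. As $B=S^{-1}(PS-SP_0)$, the estimate~\eqref{eq:B} follows from~\eqref{eq:mult}.
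\end{proof}

\subsection{Reduction to a finite matrix}
For $k\in U$ we define $G(k)e_m\coloneqq e_m/q_m(k)$ if $m\notin\mc R$, and $G(k)e_m\coloneqq0$ if $m\in\mc R$. By Lemma~\ref{lem:res}(iii), $G$ is a holomorphic family of bounded operators $L^2(\T)\to H^2(\T)$, and
\[
 P_0G=Q\,,\qquad GP_0=Q\,,\qquad\|G\|_{L^2\to L^2}\leq2\tau^{-1/2}\,.
\]

\begin{prop}\label{prop:normal}
Let $\nu>0$. For all sufficiently large $\tau$ there are holomorphic families $F_1,F_2$ on $U$ of invertible operators on $L^2(\T)$, with $\|F_1^{\pm1}\|,\|F_2^{\pm1}\|\leq C$, such that $F_2$ is also holomorphic and invertible on $H^2(\T)$ and
\begin{equation}\label{eq:normal}
 F_1PF_2=M\Pi+QP_0\,.
\end{equation}
Here $M(k)$ is an endomorphism of $\ran\Pi\cong\C^{\mc R}$. For $|k-k_0|\leq\frac1{20}\tau^{-1/2}$ we have, in operator norm,
\begin{equation}\label{eq:M}
 M(k)=\diag_{m\in\mc R}\bigl(\lambda_m+\alpha_m\cdot(k-k_0)\bigr)+O\bigl(\tau^{1/2}|k-k_0|^2+\tau^{-\nu}\bigr)\,,
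\end{equation}
where $|\lambda_m|\leq2\tau^{1/2}$ and $\alpha_m=2(m+k_0)+O(1)$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{lem:gauge} with $s\coloneqq d+3+2d\nu$. If $|m+\xi|>3\tau$, then $|q_m(k_0)|\geq\frac89|m+\xi|^2$. Together with~\eqref{eq:B} and Lemma~\ref{lem:res} this gives
\[
 |BG|_s\leq C\tau^{-1/2}\quad\text{on $U$}\,,\qquad|B\Pi|_s\leq C\quad\text{on $B(k_0,1)$}\,.
\]
So $J\coloneqq(1+BG)^{-1}$ exists on $U$ for large $\tau$, and $Z\coloneqq JB\Pi$ satisfies
\begin{equation}\label{eq:Z}
 |Z-B\Pi|_s\leq C\tau^{-1/2}\,.
\end{equation}
From $P_0+B=(1+BG)P_0+B\Pi$ we get $J(P_0+B)=P_0+Z$. Since $ZG=0$, the operator $1-GZ$ has the inverse $1+GZ$, and
\[
 (P_0+Z)(1-GZ)=P_0+Z-QZ=P_0+\Pi Z\Pi\,.
\]
Thus~\eqref{eq:normal} holds with $F_1\coloneqq JS^{-1}$, $F_2\coloneqq S(1-GZ)$ and $M\coloneqq\Pi(P_0+Z)\Pi$.

By Lemma~\ref{lem:res}(ii), the off-diagonal part of $M$ has $|\cdot|_{d+1}$-norm at most
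\[
 C\tau^{-(s-d-1)/(2d)}|Z|_s=O(\tau^{-\nu})\,.
\]
The diagonal entries are $q_m+B_{mm}+(Z_{mm}-B_{mm})$. The function $B_{mm}$ is bounded on $B(k_0,1)$, and the bracket is $O(\tau^{-1/2})$ on $U$ by~\eqref{eq:Z}. By the Cauchy estimates, on $B(k_0,\frac1{20}\tau^{-1/2})$ the function $Z_{mm}$ and its first derivatives are $O(1)$, and its second derivatives are $O(\tau^{1/2})$. Taylor's formula gives~\eqref{eq:M}.
\end{proof}

\section{Division with bounds}\label{sec:division}

\subsection{Almost diagonal matrices}
The following lemma is the place where Jordan blocks are dealt with. They can only occur where two sheets of the zero set meet, and the maximum principle lets us avoid these points.

\begin{lemma}\label{lem:matrix}
Let $N\geq\max\{1024,d\}$ and $1\leq n\leq N$. For $j=1,\ldots,n$ let $t_j(y)=b_j-a_j\cdot y$ be affine functions on $\C^{d-1}$ with
\[
 |a_j|\leq2\,,\qquad|a_i-a_j|\geq N^{-1}\quad\text{for $i\neq j$}\,.
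\]
Let $\mc M$ be a holomorphic $(n\times n)$-matrix on $\mc D\coloneqq\{(t,y)\in\C\times\C^{d-1}:|t|<4,\ |y|<1\}$ of the form
\[
 \mc M(t,y)=\diag_j\bigl(t-t_j(y)\bigr)+E(t,y)\,,\qquad\|E\|\leq N^{-8}\,.
\]
Put $\delta\coloneqq1/(16N)$.
\begin{enumerate}
\item There is $\rho\in[1,2]$ such that $\|\mc M(t,y)^{-1}\|\leq16N$ for $|t|=\rho$ and $|y|\leq\delta$.
\item Let $g\colon\mc D\to\C^n$ be holomorphic with $\dist(g,\ran\mc M)\leq\beta$ at each point of $\mc D$. Then there is a holomorphic function $v$ on $\{|t|<1,\ |y|<\delta/2\}$ such that
\[
 |g-\mc Mv|\leq2N\beta\,\sup_{\mc D}\|\mc M\|\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $\rho$ with $\bigl||b_j|-\rho\bigr|<1/(4N)$ for some $j$ form a set of measure at most $1/2$. We choose $\rho\in[1,2]$ outside this set. Then
\begin{equation}\label{eq:circle}
 |t-t_j(y)|\geq1/(8N)\qquad\text{for $|t|=\rho$, $|y|\leq\delta$ and all $j$}\,,
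\end{equation}
which implies~(i).

For~(ii) and $|y|<\delta$ we set
\begin{align*}
 v(t,y)&\coloneqq\frac1{2\pi\iu}\oint_{|\zeta|=\rho}\frac{(\mc M^{-1}g)(\zeta,y)}{\zeta-t}\,d\zeta\qquad(|t|<\rho)\,,\\
 \Lambda(t,y)&\coloneqq\frac1{2\pi\iu}\oint_{|\zeta|=\rho}\frac{(\mc M^{-1}g)(\zeta,y)}{t-\zeta}\,d\zeta\qquad(|t|>\rho)\,.
\end{align*}
Both functions are holomorphic in $(t,y)$. For fixed $y$ they continue across the circle $|t|=\rho$, and $\mc M^{-1}g=v+\Lambda$ near it. Hence $g-\mc Mv$ extends holomorphically to $|t|<4$, and the extension equals $\mc M\Lambda$ for $|t|>\rho$. By the maximum principle in $t$ it suffices to prove
\begin{equation}\label{eq:Lambda}
 |\Lambda(t,y_0)|\leq2N\beta\qquad\text{for $|t|=3$ and $|y_0|<\delta/2$}\,.
\end{equation}

We first find a circle around $y_0$ on which the $t_j$ are separated. For $a\in\C^{d-1}\setminus\{0\}$ and a uniformly distributed unit vector $e\in\C^{d-1}$, the probability of $|a\cdot e|<x|a|$ is at most $dx^2$. There are at most $N^2/2$ pairs $i<j$. Taking $x=1/(N\sqrt d)$, we find a unit vector $e$ with $|(a_i-a_j)\cdot e|\geq N^{-3}$ for all of them. Let $z_{ij}$ be the zero of the affine function $z\mapsto(t_i-t_j)(y_0+ze)$. The numbers within distance $\delta/(16N^2)$ of some $|z_{ij}|$ form a set of measure at most $\delta/16$. We choose $\rho'\in[\delta/8,\delta/4]$ outside this set. With $\eps\coloneqq N^{-7}$ we get
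\begin{equation}\label{eq:sep}
 |t_i(y)-t_j(y)|\geq\tfrac1{256}N^{-6}\geq4\eps\qquad\text{for $i\neq j$, $y=y_0+ze$, $|z|=\rho'$}\,.
\end{equation}

Fix such a point $y$. The closed discs of radius $\eps$ around the points $t_j(y)$ are pairwise disjoint by~\eqref{eq:sep}, and they do not meet the circle $|t|=\rho$ by~\eqref{eq:circle}. Outside their interiors, each matrix $\diag(t-t_j(y))+xE$ with $x\in[0,1]$ has an inverse of norm at most $2/\eps$. By the argument principle, $\det\mc M(\cdot,y)$ has exactly one zero $t_j^*$ in each of the discs that lie in $|t|<\rho$. This zero is simple, and there are no further zeros in $|t|\leq\rho$.

Consequently $\mc M(\cdot,y)^{-1}$ has a simple pole at $t_j^*$. Integration over the boundary of the disc shows that the residue $X_j$ has norm at most $2$. From $\mc M^{-1}\mc M=1$ we obtain $X_j\mc M(t_j^*,y)=0$, and so $|X_jg(t_j^*,y)|\leq2\beta$. For $|t|=3$ the residue theorem now gives
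\[
 |\Lambda(t,y)|=\Bigl|\sum_j\frac{X_jg(t_j^*,y)}{t-t_j^*}\Bigr|\leq2N\beta\,.
\]
The maximum principle for $z\mapsto\Lambda(t,y_0+ze)$ on $|z|\leq\rho'$ yields~\eqref{eq:Lambda}.
\end{proof}

\subsection{Local solutions of the periodized equation}
We set $\kappa\coloneqq9d+10$.

\begin{prop}\label{prop:division}
There is $C>0$ such that the following holds for all $k_0=\xi+\iu\tau\theta$ with $\tau$ sufficiently large.
\begin{enumerate}
\item Let $f\colon B(k_0,1)\to L^2(\T)$ be holomorphic with $\dist(f(k),\ran P(k))\leq\beta$ for all $k$. Then there is a holomorphic function $w\colon B(k_0,\tau^{-\kappa})\to H^2(\T)$ with
\[
 \|f(k)-P(k)w(k)\|\leq\tau^C\beta\,.
\]
\item Every holomorphic function $w\colon B(k_0,\frac14\tau^{-\kappa})\to H^2(\T)$ satisfies
\[
 \|w(k_0)\|\leq\tau^C\sup_k\|P(k)w(k)\|\,.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use Proposition~\ref{prop:normal} with $\nu\coloneqq2\kappa+2$. If $\mc R$ is empty, then $P^{-1}=F_2GF_1$ on $U$ and both claims are clear. Suppose that $\mc R$ is nonempty.

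Let $N\coloneqq\tau^{d+1}$, and let $r$ be one of the numbers $\tau^{-8d-8}$ and $\tau^{-\kappa-1}$. We identify $\C^{d-1}$ with the complexification of $\theta^\perp$ by means of a real orthonormal basis, and we mark components in this space by ${}^\perp$. We use the coordinates
\[
 k=k_0+r(t\theta+y)\,,\qquad(t,y)\in\mc D\,.
\]
By Lemma~\ref{lem:res}(i) we have $\theta\cdot\alpha_m=2\iu\tau+O(1)$ and $\alpha_m^\perp=2(m+\xi)^\perp+O(1)$ for $m\in\mc R$. Hence
\[
 a_m\coloneqq\frac{\alpha_m^\perp}{\theta\cdot\alpha_m}=\frac{(m+\xi)^\perp}{\iu\tau}+O\Bigl(\frac1\tau\Bigr)\,.
\]
For large $\tau$ this gives $|a_m|\leq2$. By Lemma~\ref{lem:res}(i) and~(ii), $|(m-m')^\perp|\geq c_\theta^{1/d}\tau^{1/(2d)}-1$ for distinct $m,m'\in\mc R$. So $|a_m-a_{m'}|\geq1/\tau\geq1/N$ for large $\tau$. Also $\#\mc R\leq N$.

Put $\Theta\coloneqq r\diag(\theta\cdot\alpha_m)$ and $\mc M\coloneqq\Theta^{-1}M$. By~\eqref{eq:M},
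\[
 \mc M=\diag\Bigl(t+a_m\cdot y+\frac{\lambda_m}{r\,\theta\cdot\alpha_m}\Bigr)+E\,,\qquad\|E\|\leq C\,\frac{\tau^{1/2}r^2+\tau^{-\nu}}{r\tau}\leq r\leq N^{-8}\,.
\]
Thus Lemma~\ref{lem:matrix} applies. The norms of $\Theta$, $\Theta^{-1}$ and $\mc M$ are bounded by fixed powers of $\tau$.

For~(i) we take $r=\tau^{-8d-8}$. By~\eqref{eq:normal} we have $\dist(\Pi F_1f,\ran M)\leq C\beta$. Lemma~\ref{lem:matrix}(ii), applied to $g\coloneqq\Theta^{-1}\Pi F_1f$, gives a holomorphic function $v$ with values in $\ran\Pi$ and
\[
 \|\Pi F_1f-Mv\|\leq\tau^C\beta\,.
\]
It is defined on the ball of radius $r/(32N)\geq\tau^{-\kappa}$ around $k_0$. The function $w\coloneqq F_2(v+GF_1f)$ satisfies $F_1(f-Pw)=\Pi F_1f-Mv$, which proves~(i).

For~(ii) we take $r=\tau^{-\kappa-1}$. By Lemma~\ref{lem:matrix}(i) and~\eqref{eq:normal} we have $\|P(k)^{-1}\|\leq\tau^C$ on the circle $k=k_0+rt\theta$, $|t|=\rho$. Its radius is less than $\frac14\tau^{-\kappa}$. The maximum principle in $t$ gives~(ii).
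\end{proof}

\section{Solution of the transposed equation on half-spaces}\label{sec:halfspace}

\begin{prop}\label{prop:half}
Let $\varphi\in L^2(\R^d)$ be nonzero with compact support, and let $h\in\R$. Suppose that there is $C_0>0$ such that, for all sufficiently large $\tau$,
\[
 \Bigl|\int\varphi\,\psi_{k,p}\,dx\Bigr|\leq C_0e^{h\tau}\qquad\text{for all $(k,p)\in\mc B_0$ with $|\Ima k+\tau\theta|<1$}\,.
\]
Let $h'\coloneqq\max\{h,h_{\supp\varphi}(\theta)\}$. Then the equation $L^tw=\varphi$ has a solution $w\in H^2_{\mathrm{loc}}$ on the half-space $\{\theta\cdot x>h\}$ that vanishes on $\{\theta\cdot x>h'\}$.
\end{prop}

\begin{proof}
Let $f$ be the Floquet transform of $\varphi$. For a large number $\tau_1$ we consider the real manifold
\[
 \Sigma\coloneqq\{k=\xi+\iu\tau\theta:\xi\in\R^d\,,\ \tau\geq\tau_1\}\,.
\]

\emph{Step 1: a partition of unity.} There is a smooth, locally finite partition of unity $(\chi_j)$ on $\Sigma$ with the following properties:
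\begin{itemize}
\item $\supp\chi_j\subset B(k_j,\frac14\tau_j^{-\kappa})$ for some point $k_j=\xi_j+\iu\tau_j\theta$ of $\Sigma$;
\item $\sum_j|\nabla\chi_j|\leq C\tau^\kappa$;
\item the translations by $\Gamma^*$ permute the pairs $(\chi_j,k_j)$ freely.
\end{itemize}
Indeed, subdivide $[\tau_1,\infty)$ so that the successor of a division point $\tau$ is $\tau+\frac1{16}\tau^{-\kappa}$. Take a partition of unity in $\tau$ with one member for each division point, supported between its neighbors. Multiply the member at $\tau$ by the members of a $\Gamma^*$-invariant partition of unity in $\xi$ whose supports have radius $\frac1{16}\tau^{-\kappa}$ and bounded overlap. All derivatives can be taken to be $O(\tau^\kappa)$.

\emph{Step 2: local solutions.} By Lemma~\ref{lem:dist} and the hypothesis, the distance from $f(k)$ to $\ran P(k)$ is $O(e^{h\tau_j})$ on $B(k_j,1)$. Proposition~\ref{prop:division}(i) provides holomorphic functions $W_j\colon B(k_j,\tau_j^{-\kappa})\to H^2(\T)$ with
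\begin{equation}\label{eq:W1}
 \|f-PW_j\|\leq\tau_j^Ce^{h\tau_j}\,.
\end{equation}
We choose $W_j$ for one index in each $\Gamma^*$-orbit. To the translate of this index by $m$ we assign the function $k\mapsto e_{-m}W_j(k-m)$. By~\eqref{eq:equiv} this preserves~\eqref{eq:W1}.

Let $k=\xi+\iu\tau\theta$ lie in $\supp\chi_i\cap\supp\chi_j$. Then $\tau_i$ and $\tau_j$ differ from $\tau$ by at most $1$, and both $W_i$ and $W_j$ are defined on $B(k,\frac14\tau^{-\kappa})$. We apply Proposition~\ref{prop:division}(ii), centered at $k$, to $W_i-W_j$ and to $W_j$. With~\eqref{eq:W1} and~\eqref{eq:fbound} we obtain
\begin{equation}\label{eq:W2}
 \|W_i(k)-W_j(k)\|\leq\tau^Ce^{h\tau}\,,\qquad\|W_j(k)\|\leq\tau^Ce^{h'\tau}\,.
\end{equation}

\emph{Step 3: patching.} The function $W\coloneqq\sum_j\chi_jW_j$ is smooth on $\Sigma$ with values in $H^2(\T)$, and $e^{\iu k\cdot x}W(k)$ is $\Gamma^*$-periodic in $\xi$. The vector field
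\[
 Y\coloneqq\partial_\tau-\iu\,\theta\cdot\nabla_\xi
\]
annihilates the restriction to $\Sigma$ of each holomorphic function. Since $\sum_jY\chi_j=0$, we have $YW=\sum_j(Y\chi_j)(W_j-W_i)$ on $\supp\chi_i$. Therefore~\eqref{eq:W1} and~\eqref{eq:W2} give
\begin{equation}\label{eq:W3}
 \|YW\|\leq\tau^Ce^{h\tau}\,,\qquad\|f-PW\|\leq\tau^Ce^{h\tau}\,,\qquad\|W\|\leq\tau^Ce^{h'\tau}\,.
\end{equation}

\emph{Step 4: passage to the limit.} For $\tau\geq\tau_1$ we define $w_\tau\in H^2_{\mathrm{loc}}(\R^d)$ by
\[
 w_\tau\coloneqq\int_{\R^d/\Gamma^*}e^{\iu k\cdot x}W(k)\,d\xi\,,\qquad k=\xi+\iu\tau\theta\,.
\]
The integral of a $\xi$-derivative of a periodic function vanishes, and $Ye^{\iu k\cdot x}=0$. Together with~\eqref{eq:inversion} this shows that
\[
 \partial_\tau w_\tau=\int e^{\iu k\cdot x}\,YW\,d\xi\,,\qquad\varphi-L^tw_\tau=\int e^{\iu k\cdot x}(f-PW)\,d\xi\,.
\]
We have $|e^{\iu k\cdot x}|=e^{-\tau\theta\cdot x}$. By~\eqref{eq:local} and~\eqref{eq:W3}, both right hand sides decay exponentially in $\tau$ in the $L^2$-norm on each compact subset of $\{\theta\cdot x>h\}$. So $w_\tau$ converges in $L^2_{\mathrm{loc}}$ on this half-space. The limit $w$ solves $L^tw=\varphi$, and it lies in $H^2_{\mathrm{loc}}$ by interior regularity. The last estimate in~\eqref{eq:W3} shows that $w_\tau\to0$ on $\{\theta\cdot x>h'\}$.
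\end{proof}

\section{Proofs of the main theorems}\label{sec:end}

From now on the mean value of $A$ is again arbitrary.

\subsection{The support theorem}

\begin{lemma}\label{lem:move}
Let $\varphi$ and $K$ satisfy Theorem~\ref{thm:support}$\mathrm{(ii)}$, and let $K_1$ be a compact neighborhood of $K$. Then $\varphi=\varphi_1+L^tw_1$, where $\varphi_1\in L^2(\R^d)$ is supported in $K_1$, and $w_1\in H^2(\R^d)$ is supported in the convex hull $\widehat K$ of $K\cup\supp\varphi$.
\end{lemma}

\begin{proof}
Since $d\geq2$, the complement of $\widehat K$ is connected. So $w$ vanishes there by unique continuation. Let $\chi$ be smooth, equal to $0$ near $K$ and equal to $1$ outside $K_1$. Then $w_1\coloneqq\chi w$ and $\varphi_1\coloneqq\varphi-L^tw_1$ have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Assume~(ii). We apply Lemma~\ref{lem:move} to the closed $\eps$-neighborhood $K_1$ of $K$. Then $\int\varphi\psi_{k,p}\,dx=\int\varphi_1\psi_{k,p}\,dx$. As $\omega_{K_1}(k)=e^{\eps|\Ima k|}\omega_K(k)$, condition~(i) follows from~\eqref{eq:local}.

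Assume~(i) and $\varphi\neq0$. By Section~\ref{sec:reductions} we may suppose that $A$ has mean value zero. For each Diophantine $\theta$ and each $\eps>0$, the hypothesis of Proposition~\ref{prop:half} holds with $h=h_K(\theta)+\eps$. We obtain a solution $w^{\theta,\eps}$ of $L^tw=\varphi$ on the half-space
\[
 \mc H^{\theta,\eps}\coloneqq\{\theta\cdot x>h_K(\theta)+\eps\}
\]
that vanishes on $\{\theta\cdot x>h_{\widehat K}(\theta)+\eps\}$.

Any two of these solutions agree where both are defined. Indeed, if $\theta'=-\theta$, then $\mc H^{\theta,\eps}$ and $\mc H^{\theta',\eps'}$ are disjoint. Otherwise $\theta+\theta'$ has a positive product with both $\theta$ and $\theta'$. For large $t$, the point $t(\theta+\theta')$ then lies in both half-spaces, and both solutions vanish near it. The intersection of the half-spaces is convex, so unique continuation applies to the difference of the solutions.

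As the Diophantine vectors are dense and $K$ is convex, the half-spaces $\mc H^{\theta,\eps}$ cover $\R^d\setminus K$. Hence the $w^{\theta,\eps}$ define a solution $w$ on $\R^d\setminus K$. For the same reason, $w$ vanishes outside $\widehat K$.
\end{proof}

\subsection{The Runge property}

\begin{proof}[Proof of Theorem~\ref{thm:runge}]
Let $\varphi\in L^2$ have compact support in $\Omega$ and annihilate $\psi_{k,p}$ for all $(k,p)\in\mc B_R$. By the Hahn--Banach theorem it suffices to show that $\varphi$ annihilates $\Sol(\Omega)$.

We apply Theorem~\ref{thm:support} to $K=\{x_0\}$ and to $K=\{x_1\}$ for two distinct points $x_0,x_1$. The two solutions vanish near infinity, so they agree on the connected set $\R^d\setminus\{x_0,x_1\}$. Together they define a function $w\in H^2(\R^d)$ with compact support and $L^tw=\varphi$.

By unique continuation, $w$ vanishes on the unbounded component of the set $\R^d\setminus\supp\varphi$. Let $O$ be a bounded component. Its boundary lies in $\Omega$. Hence $O\setminus\Omega$ is compact and relatively open in $\R^d\setminus\Omega$. If it were nonempty, it would contain a compact component of $\R^d\setminus\Omega$. So $O\subset\Omega$, and $\supp w$ is a compact subset of $\Omega$. For $u\in\Sol(\Omega)$ we conclude that $\int\varphi u\,dx=\int w\,Lu\,dx=0$.
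\end{proof}

\subsection{Endgame}
Let $\Omega$ be nonempty, open and convex. The next proposition makes Theorem~\ref{thm:support} uniform in $\varphi$.

\begin{prop}\label{prop:estimate}
Let $K\subset\Omega$ be nonempty, compact and convex. For a continuous functional $\ell$ on $\Sol(\Omega)$ put
\[
 \mc N(\ell)\coloneqq\sup_{(k,p)\in\mc B_R}\frac{|\ell(\psi_{k,p})|}{\omega_K(k)}\,.
\]
Then there are a compact set $K_2\subset\Omega$ and $C>0$ such that
\[
 |\ell(u)|\leq C\,\mc N(\ell)\,\|u\|_{L^2(K_2)}
\]
for all $u\in\Sol(\Omega)$ and all $\ell$ with $\mc N(\ell)<\infty$.
\end{prop}

\begin{proof}
Let $K_1$ be a compact neighborhood of $K$, and let $K_2$ be a compact neighborhood of $K_1$, both contained in $\Omega$. For $i=1,2$ let $\mc E_i$ be the Banach space of functionals on $\Sol(\Omega)$ that are bounded with respect to $\|\cdot\|_{L^2(K_i)}$, with the dual norm. By interior regularity, the solutions with $\|u\|_{L^2(K_2)}\leq1$ form a precompact subset of $L^2(K_1)$. Hence the inclusion $\mc E_1\to\mc E_2$ is compact.

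Let $\mc E$ be the space of continuous functionals with $\mc N(\ell)<\infty$. We represent $\ell\in\mc E$ by a function $\varphi\in L^2$ with compact support in $\Omega$. Theorem~\ref{thm:support} and Lemma~\ref{lem:move} give $\varphi=\varphi_1+L^tw_1$. Since $\Omega$ is convex, $w_1$ has compact support in $\Omega$. So $\ell$ is also represented by $\varphi_1$, and therefore $\mc E\subseteq\mc E_1$.

With the norm $\mc N+\|\cdot\|_{\mc E_2}$, the space $\mc E$ is complete. Convergence in $\mc E$ or in $\mc E_1$ implies pointwise convergence on $\Sol(\Omega)$, so the inclusion $\mc E\to\mc E_1$ has a closed graph. Hence
\begin{equation}\label{eq:cg}
 \|\ell\|_{\mc E_1}\leq C\bigl(\mc N(\ell)+\|\ell\|_{\mc E_2}\bigr)\qquad\text{for $\ell\in\mc E$}\,.
\end{equation}
If the claim were false, there would be $\ell_n\in\mc E$ with $\|\ell_n\|_{\mc E_2}=1$ and $\mc N(\ell_n)\to0$. By~\eqref{eq:cg} and compactness, a subsequence would converge in $\mc E_2$ to some $\ell\neq0$ with $\mc N(\ell)=0$. This contradicts Theorem~\ref{thm:runge}, as the complement of a convex set has no compact component.
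\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refined}]
Let $\mc X$ be the space of sequences that satisfy~\eqref{eq:coeff}, with the seminorms $\|\cdot\|_K$. By~\eqref{eq:local} and interior regularity,
\[
 T\colon\mc X\to\Sol(\Omega)\,,\qquad Tc\coloneqq\sum_jc_j\psi_{k_j,p_j}\,,
\]
is well-defined and continuous. We have to show that $T$ is surjective.

Let $K$, $K_2$ and $C$ be as in Proposition~\ref{prop:estimate}, and let $\mc V_K$ be the closure of $T(\{\|c\|_K\leq1\})$ in $\Sol(\Omega)$. This set is absolutely convex. If $u\notin\mc V_K$, there is a continuous functional $\ell$ with $|\ell|\leq1$ on $\mc V_K$ and $|\ell(u)|>1$. In particular, $|\ell(\psi_{k_j,p_j})|\leq\omega_K(k_j)$ for all $j$. Both sides depend continuously on $(k,p)\in\mc B_R$, and the sequence is dense. So $\mc N(\ell)\leq1$, and Proposition~\ref{prop:estimate} gives $\|u\|_{L^2(K_2)}>1/C$. Thus $\mc V_K$ is a neighborhood of $0$.

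Now let $K^1\subseteq K^2\subseteq\ldots$ be compact convex subsets of $\Omega$ whose interiors cover $\Omega$, and let $u\in\Sol(\Omega)$. After scaling we may assume that $u\in2^{-1}\mc V_{K^1}$. Since each $\mc V_{K^n}$ is a neighborhood of $0$, we can choose inductively $c^n\in\mc X$ with $\|c^n\|_{K^n}\leq2^{-n}$ such that the remainder $u^n\coloneqq u-T(c^1+\ldots+c^n)$ satisfies
\[
 u^n\in2^{-n-1}\mc V_{K^{n+1}}\,,\qquad\|u^n\|_{L^2(K^n)}\leq2^{-n}\,.
\]
The series $\sum_nc^n$ converges absolutely in each seminorm of $\mc X$. Its sum $c$ belongs to $\mc X$ and satisfies $Tc=u$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} S.~Armstrong, T.~Kuusi, and C.~Smart, \emph{Large-scale analyticity and unique continuation for periodic elliptic equations}, arXiv:2005.01199.

\bibitem{Aronszajn} N.~Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. (9) \textbf{36} (1957), 235--249.

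\bibitem{Ehrenpreis} L.~Ehrenpreis, \emph{Fourier analysis in several complex variables}, Wiley-Interscience, 1970.

\bibitem{Faddeev} L.~D. Faddeev, \emph{Increasing solutions of the Schr\"odinger equation}, Dokl. Akad. Nauk SSSR \textbf{165} (1965), 514--517.

\bibitem{FKT} J.~Feldman, H.~Kn\"orrer, and E.~Trubowitz, \emph{The perturbatively stable spectrum of a periodic Schr\"odinger operator}, Invent. Math. \textbf{100} (1990), 259--300.

\bibitem{Karpeshina} Yu.~E. Karpeshina, \emph{Perturbation theory for the Schr\"odinger operator with a periodic potential}, Lecture Notes in Math., vol. 1663, Springer, 1997.

\bibitem{Korobeinik} Yu.~F. Korobeinik, \emph{Representing systems}, Russian Math. Surveys \textbf{36} (1981), no.~1, 75--137.

\bibitem{Kuchment82} P.~Kuchment, \emph{Representations of solutions of periodic partial differential equations}, Math. USSR-Izv. \textbf{21} (1983), 93--117.

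\bibitem{KuchmentBook} P.~Kuchment, \emph{Floquet theory for partial differential equations}, Birkh\"auser, 1993.

\bibitem{KuchmentSurvey} P.~Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. \textbf{53} (2016), 343--414.

\bibitem{KP} P.~Kuchment and Y.~Pinchover, \emph{Integral representations and Liouville theorems for solutions of periodic elliptic equations}, J. Funct. Anal. \textbf{181} (2001), 402--446.

\bibitem{KS} S.~Kusiak and J.~Sylvester, \emph{The scattering support}, Comm. Pure Appl. Math. \textbf{56} (2003), 1525--1548.

\bibitem{Lax} P.~D. Lax, \emph{A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. \textbf{9} (1956), 747--766.

\bibitem{Liu} W.~Liu, \emph{Irreducibility of the Bloch variety for periodic Schr\"odinger operators in arbitrary dimension}, arXiv:2609.16763.

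\bibitem{Malgrange} B.~Malgrange, \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}, Ann. Inst. Fourier \textbf{6} (1956), 271--355.

\bibitem{NU} G.~Nakamura and G.~Uhlmann, \emph{Global uniqueness for an inverse boundary problem arising in elasticity}, Invent. Math. \textbf{118} (1994), 457--474.

\bibitem{PalamodovBook} V.~P. Palamodov, \emph{Linear differential operators with constant coefficients}, Springer, 1970.

\bibitem{Palamodov93} V.~P. Palamodov, \emph{Harmonic synthesis of solutions of elliptic equation with periodic coefficients}, Ann. Inst. Fourier \textbf{43} (1993), 751--768.

\bibitem{Sobolev} A.~V. Sobolev, \emph{Absolute continuity of the periodic magnetic Schr\"odinger operator}, Invent. Math. \textbf{137} (1999), 85--112.

\bibitem{Thomas} L.~E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. \textbf{33} (1973), 335--343.

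\bibitem{ZelenkoKuchment} L.~B. Zelenko and P.~A. Kuchment, \emph{On the Floquet representation of exponentially increasing solutions of elliptic equations with periodic coefficients}, Dokl. Akad. Nauk SSSR \textbf{239} (1978), 1283--1284.

\end{thebibliography}

\end{document}
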